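\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{\large\textbf{STABILITY OF THE LEE-YANG PHASE DIAGRAM\\ AT ALL NON-CRITICAL TEMPERATURES}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
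We consider the Ising ferromagnet on $\Z^d$, $d\geq2$, at an arbitrary temperature below the critical one, and add a weak finite-range interaction, classical or quantum, with no condition on its sign or symmetry. We prove that there is exactly one phase transition as the magnetic field varies, that it is of first order, and that exactly two translation-invariant pure phases coexist there. If the perturbation is spin-flip symmetric, the Lee-Yang theorem remains exactly true in a strip around the real axis, where the zeroes have a smooth positive density. Above the critical temperature, the strip contains no zeroes.
\end{abstract}

\section{Introduction}

In 1952, Yang and Lee traced phase transitions back to zeroes of the partition function that approach the real axis. For the Ising ferromagnet, they proved that all zeroes in the magnetic field $h$ are purely imaginary \cite{LY}. The resulting phase diagram, a single line of first-order transitions ending at a critical point, has become the standard picture of a uniaxial magnet and of condensation.

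The models covered by their theorem and its extensions are surveyed by Fr\"ohlich and Rodriguez \cite{FR}, who derive analyticity and uniqueness of correlations from it. These models are quite special. An arbitrarily weak three-spin term, or a weak frustrating bond, puts a system beyond the reach of the circle theorem and of the usual correlation inequalities. One expects the phase diagram to be insensitive to such terms. In the ordered phase, this has been proved, to our knowledge, only at very low temperatures, where Pirogov-Sinai theory applies. Here we prove it at every temperature except the critical one.

The setting is as follows. Let $d\geq2$. Each site $u$ carries a space $\mathbb{C}^2$, with a basis labelled by $\sigma_u=\pm1$. Distances are measured in the maximum norm, and the words \textit{adjacent} and \textit{connected}, applied to sets of sites, refer to steps of length one in this norm. An \textit{interaction} $\Phi$ assigns to each finite, non-empty, connected $X\subset\Z^d$ an operator $\Phi(X)$ on $(\mathbb{C}^2)^{\otimes X}$. (Connectedness is no restriction, since supports can be enlarged.) All interactions are translation-invariant and of finite, but arbitrary, range. We set
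\begin{equation*}
\norm{\Phi}_\kappa=\sum_{X\ni0}e^{\kappa|X|}\norm{\Phi(X)}.
\end{equation*}
Classical interactions correspond to diagonal operators. We call $\Phi$ \textit{even} if each $\Phi(X)$ commutes with the spin flip $|\sigma\rangle\mapsto|{-\sigma}\rangle$. On the torus $(\Z/n\Z)^d$, with $n$ large compared to the range of $\Phi$, the partition function is
\begin{equation}\label{Z}
Z_n(h,\Phi)=\operatorname{tr}\exp\Big[\beta\sum_{\langle u,v\rangle}\sigma_u\sigma_v+h\sum_u\sigma_u-\sum_X\Phi(X)\Big],
\end{equation}
where the first sum is over nearest neighbors. For real $h$ and self-adjoint $\Phi$, the pressure is $p(h,\Phi)=\lim_n n^{-d}\log Z_n(h,\Phi)$. An \textit{equilibrium state} is a translation-invariant state satisfying the variational principle \cite{Is}. By $\beta_c$ and $m^*=\partial_hp(0+,0)$ we denote the critical point and the spontaneous magnetization of the unperturbed model.

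Our main result is the following.

\begin{theorem}\label{main}
Let $\beta>\beta_c$. There are $\kappa,t_0,c>0$ and $N\in\mathbb{N}$, depending only on $\beta$ and $d$, such that the following holds for every self-adjoint $\Phi$ with $\norm{\Phi}_\kappa\leq1$ and all sufficiently large multiples $n$ of $N$.
\begin{enumerate}
\item[(i)] There is a real number $h_c=O(\norm{\Phi}_\kappa)$, depending smoothly on $\Phi$, such that $p(\cdot,\Phi)$ is real-analytic on $\mathbb{R}\setminus\{h_c\}$. At $h_c$, its derivative jumps by $2m^*+O(\norm{\Phi}_\kappa)>0$. The equilibrium state is unique for $h\neq h_c$, and there are exactly two extremal equilibrium states for $h=h_c$.
\item[(ii)] There is a smooth function $h_c(t)$, with $h_c(0)=h_c$, such that every zero of $Z_n(\cdot,\Phi)$ in the strip $|\im h|\leq t_0$ satisfies $|\re h-h_c(\im h)|\leq e^{-cn}$.
\item[(iii)] If $\Phi$ is even, then $h_c=0$, and all zeroes in this strip are simple and purely imaginary. If they are denoted by $\pm it_k$, with $0<t_1<t_2<\dots$, then
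\begin{equation}\label{quant}
n^d\,\vartheta(t_k)=\pi\big(k-\tfrac12\big)+O(e^{-cn}),
\end{equation}
and $k$ runs up to $n^d\vartheta(t_0)/\pi+O(1)$. Here $\vartheta$ is a smooth odd function, independent of $n$, with $\vartheta'>0$ and $\vartheta'(0)=\partial_hp(0+,\Phi)$.
\end{enumerate}
If $\beta<\beta_c$, there are $\kappa,t_0,N$ such that, for $\Phi$ and $n$ as above, the strip contains no zeroes. The pressure is then analytic, and the equilibrium state unique, for all real $h$.
\end{theorem}

``Smooth'' means $C^\infty$. Smoothness and holomorphy in $\Phi$ always refer to finite-dimensional families of interactions. Part (i) is the Gibbs phase rule in a full neighborhood of the Ising interaction, and part (iii) is a local Lee-Yang theorem without ferromagnetic conditions. Formula \eqref{quant} appears to be new even for $\Phi=0$, unless $\beta$ is large. The permitted size of $\Phi$ depends on $\beta$, and nothing is claimed at $\beta_c$.

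Section \ref{survey} reviews earlier work and collects our tools. There we also use the Lee-Yang theorem to dispose of fields with $|\re h|$ bounded away from zero. The central step is taken in Section \ref{contours}. We show that, for every $\beta>\beta_c$, the perturbed system can be rewritten as a contour model with an \textit{arbitrarily large} Peierls constant, in which the two phases of the Ising model play the role of ground states. This model is analyzed in Section \ref{phases}, where Theorem \ref{main} is proved. Section \ref{apps} contains some applications.

\section{Earlier results and tools}\label{survey}

\subsection*{Beyond ferromagnetic pair interactions}

Ruelle \cite{Ru2} showed that, among even classical interactions, only ferromagnetic pair interactions obey the circle theorem at all temperatures. Particular many-body interactions are treated at low temperatures in \cite{LR,LRS}. For large $\beta$, part (i) of Theorem \ref{main} belongs to Pirogov-Sinai theory \cite{PS,Za,BI,BK} and its quantum versions \cite{BKU,DFF}. In the same regime, results of the type (ii) and (iii) are due to Biskup, Borgs, Chayes, Kleinwaks and Koteck\'y \cite{BBCKK,BBCK}. Little has been known about the zeroes closer to $\beta_c$; see the discussion in \cite{HJN}.

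For classical perturbations and $\beta<\beta_c$, absence of a transition follows from the strong mixing proved in \cite{DSS} and the theory of \cite{DS}. In two dimensions, even classical perturbations in zero field are accessible to fermionic methods \cite{GGM}.

The work closest to ours in method is that of Ott \cite{Ott1,Ott2}. He coarse-grained Glauber dynamics in space-time to prove that the zero-field Ising pressure is analytic in $\beta\neq\beta_c$. D'Alimonte and Gassmann \cite{DG} have since proved analyticity of the spontaneous magnetization. We borrow Ott's use of the dynamics. A change of $\beta$, however, favors neither phase, whereas we must keep track of the competition between the two.

\subsection*{Polymers}

Let $b=3^d$. We write $\partial D$ for the set of sites outside $D$ that are adjacent to $D$, so that $|D\cup\partial D|\leq b|D|$. Two sets are \textit{compatible} if their distance is at least 2. The complement of a finite connected $\Gamma\subset\Z^d$ consists of an infinite component, the \textit{exterior}, and of finite ones, the \textit{holes}. The \textit{fill} of $\Gamma$ is the union of $\Gamma$ and its holes. The holes contain at most $|\Gamma|\diam\Gamma$ sites. For every component $H$ of the complement,
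\begin{equation}\label{timar}
\partial\Gamma\cap H\text{ is connected;}
\end{equation}
see \cite{Ti}. A connected subset of $\T=(\Z/L\Z)^d$ is \textit{short} if its diameter is less than $L/10$, and \textit{long} otherwise. Short sets are identified with subsets of $\Z^d$, and the above notions apply to them. A long set never lies in a hole of a short one.

A \textit{polymer} $\gamma$ is a finite connected set $\Gamma$ carrying one of at most $2^{b|\Gamma|}$ labels. Given activities $\zeta(\gamma)$, let $\Xi=\sum\prod\zeta(\gamma)$, summed over pairwise compatible subfamilies of a given finite set of polymers. We use the cluster expansion \cite{KP} in the following form. For any $\varepsilon_d>0$ there is $\tau_0$ such that, if $|\zeta(\gamma)|\leq e^{-\tau_0|\Gamma|}$, then $\Xi\neq0$ and
\begin{equation}\label{KP}
\log\Xi=\sum_{\cC}\varphi(\cC)\prod_{\gamma\in\cC}\zeta(\gamma),\qquad
\sum_{\cC\ni x}|\varphi(\cC)|\,e^{-(\tau_0-1)\norm{\cC}}\leq\varepsilon_d .
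\end{equation}
Here $\cC$ runs over multisets of polymers with connected union, $\norm{\cC}$ is their total size, and the coefficients $\varphi(\cC)$ do not depend on the activities.

Suppose that $\zeta$ is translation-invariant on $\Z^d$. Let $\Xi(D)$ involve the polymers whose fill lies in $D$, and let $\psi$ be the corresponding pressure. A cluster through $x\in D$ can be missing from $\log\Xi(D)$ only if $\norm{\cC}\geq\operatorname{dist}(x,D^c)$. Hence, fixing $\varepsilon_d\leq1/12$ small enough, we have
\begin{equation}\label{bulk}
|\psi|\leq1,\qquad\big|\log\Xi(D)-\psi|D|\big|\leq|\partial D|,
\end{equation}
and
\begin{equation}\label{tail}
\text{changing activities of polymers with $|\Gamma|\geq r$ changes $\psi$ by at most $e^{-r}/4$,}
\end{equation}
provided the new activities obey the same bound. For $D\subset\T$ we let $\Xi(D)$ involve short polymers only. Then \eqref{bulk} holds with an additional error of at most $L^de^{-L/10}$.

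\subsection*{What the circle theorem gives}

We first express a quantum perturbation through functions of classical spins. Let $\mathsf{E}(\sigma)=\beta\sum\sigma_u\sigma_v+h\sum\sigma_u$, and let $Y^-$ be the set of minus spins in $Y$.

\begin{lemma}\label{dyson}
For $\beta\geq0$ and $\epsilon\in(0,1)$ there is $\kappa$ such that, for $\re h\geq0$ and every interaction with $\norm{\Phi}_\kappa\leq2$, self-adjoint or not,
\begin{equation*}
Z_n(h,\Phi)=\sum_\sigma e^{\mathsf{E}(\sigma)}\sum_{Y}w_Y(\sigma),\qquad|w_Y(\sigma)|\leq\epsilon^{|Y|}e^{2|Y^-|\re h}.
\end{equation*}
Here $Y$ runs over all sets of sites, $w_\emptyset=1$, and $w_Y$ depends only on the spins in $Y$, factorizes over the components of $Y$, and is holomorphic in $\Phi$. For $h=0$, taking the adjoint of $\Phi$ conjugates $w_Y$, and flipping the spins in $\Phi$ turns $w_Y(\sigma)$ into $w_Y(-\sigma)$.
\end{lemma}

\begin{proof}
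For a collection $\cX$ of supports, put
\begin{equation*}
v_\cX(\sigma)=\sum_{\cX'\subset\cX}(-1)^{|\cX\setminus\cX'|}e^{-\mathsf{E}(\sigma)}\big\langle\sigma\big|e^{\mathsf{E}-\sum_{X\in\cX'}\Phi(X)}\big|\sigma\big\rangle .
\end{equation*}
Let $w_Y$ be the sum of $v_\cX$ over all $\cX$ with $\bigcup_{X\in\cX}(X\cup\partial X)=Y$. The matrix elements may be computed in the span of the configurations that agree with $\sigma$ off $S=\bigcup_{X\in\cX}X$. On this space, $\mathsf{E}-\mathsf{E}(\sigma)$ is a sum of terms belonging to the different components of $Y$. This gives all the assertions except the bound.

On the same space, $\re(\mathsf{E}-\mathsf{E}(\sigma))\leq4d\beta|S|+2|Y^-|\re h$. The Dyson series for $v_\cX$ consists of the terms in which each $X\in\cX$ occurs at least once. Therefore
\begin{equation*}
|v_\cX(\sigma)|\leq e^{2|Y^-|\re h}\prod_{X\in\cX}\big(e^{\norm{\Phi(X)}}-1\big)e^{4d\beta|X|}.
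\end{equation*}
If $e^\kappa\geq2e^{4d\beta}(e^2/\epsilon)^b$, the sum of these products over $\cX$ is at most $(\epsilon/e^2)^{|Y|}\prod_{X\subset Y}(1+e^{\kappa|X|}\norm{\Phi(X)})\leq\epsilon^{|Y|}$.
\end{proof}

For classical perturbations, the next result goes back to Ruelle \cite{Ru1}.

\begin{proposition}\label{outer}
For $\beta\geq0$ and $\eta>0$ there is $\kappa$ such that $Z_n(h,\Phi)\neq0$ whenever $|\re h|\geq\eta$ and $\norm{\Phi}_\kappa\leq2$.
\end{proposition}

\begin{proof}
After a spin flip, we may assume that $\re h\geq\eta$. Fix $h$ and consider the multi-affine polynomials
\begin{equation*}
P(z)=\sum_\sigma e^{\beta\sum\sigma_u\sigma_v}\prod_{u:\sigma_u=-1}z_u,\qquad Q(z)=\sum_\sigma\sum_Yw_Y(\sigma)\prod_{u:\sigma_u=-1}z_u .
\end{equation*}
By the Lee-Yang theorem, $P\neq0$ if all $|z_u|<1$. If all $|z_u|\leq e^{-2\re h}$, then $Q(z)/\prod_u(1+z_u)$ is a polymer partition function with activities bounded by $(2\epsilon/(1-e^{-2\eta}))^{|Y|}$. For small $\epsilon$, it does not vanish. By compactness, $Q\neq0$ on an open polydisc of some radius $r>e^{-2\re h}$. By Asano contraction \cite{As}, \cite[Proposition 2(c)]{Ru2}, the coefficientwise product $P*Q$ has no zeroes in this polydisc either. But $Z_n=e^{hn^d}(P*Q)(e^{-2h},\dots,e^{-2h})$.
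\end{proof}

For a fixed perturbation, this leaves open a band around the imaginary axis. The phase transition takes place inside that band.

\subsection*{The random-cluster model}

Let $\omega$ be an FK-Ising configuration on the nearest-neighbor edges, with parameter $\mathsf{p}=1-e^{-2\beta}$. On the torus, giving its open clusters independent uniform signs produces the Ising model in zero field \cite{Gr}. Let $\phi^1_\Lambda$ and $\phi^0_\Lambda$ be the wired and free measures in a cube $\Lambda$.

We divide the lattice into \textit{blocks} $B_x=Nx+\{0,\dots,N-1\}^d$, and let $B^r_x$ be the union of the $B_y$ with $|y-x|\leq r$. We call $x$ \textit{regular} if the restriction of $\omega$ to $B^1_x$ has exactly one cluster of diameter at least $N-1$, the \textit{big cluster} of $x$, and if $B_x$ contains an open path of diameter $N-1$. We need two known facts, valid for all $\beta>\beta_c$:
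\begin{gather}
\phi^1_{\Lambda_r}(e\text{ is open})-\phi^0_{\Lambda_r}(e\text{ is open})\leq Ce^{-cr},\label{F1}\\
\phi^1_{B_x^2}(x\text{ is not regular})\leq Ce^{-cN}.\label{F2}
\end{gather}
Here $\Lambda_r$ is the cube of radius $r$ around an endpoint of the edge $e$. For $d\geq3$, \eqref{F1} is due to Duminil-Copin, Goswami and Raoufi \cite[Corollary 1.4]{DGR}, and \eqref{F2} to Pisztora \cite[Theorem 3.1]{Pi} and Bodineau \cite{Bo}. For $d=2$, both follow by duality from exponential decay in the subcritical phase \cite{DRT}.

\section{Contours at all subcritical temperatures}\label{contours}

In this section $\beta>\beta_c$ and $n=NL$, and $\T=(\Z/L\Z)^d$ indexes the blocks. We put $h=0$, since a small field can be included in $\Phi$.

A \textit{contour} $\gamma$ is a finite connected set $\Gamma\subset\Z^d$ with a sign on each component of its complement. It is an \textit{$s$-contour} if its exterior has sign $s$. Given weights $\rho(\gamma)$, let $Z^s(D)=\sum\prod\rho(\gamma)$. The sum is over families of pairwise compatible contours, with fills in $D$, whose signs \textit{match}: the exterior sign of each contour is that of the smallest hole containing it, and is $s$ if there is no such hole. For $D\subset\T$, only short contours are allowed.

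A \textit{network} is a non-empty set $\cN\subset\T$ all of whose components are long, with a sign on each component of its complement. We write $D_\pm$ for the set of sites outside $\cN\cup\partial\cN$ that carry the sign $\pm$.

\begin{proposition}\label{rep}
For every $\tau>0$ there are $N$, $\kappa_0$ and translation-invariant weights $\rho(\gamma)$, holomorphic in $\Phi$ and independent of $L$, such that, for $\norm{\Phi}_{\kappa_0}\leq2$ and large $L$,
\begin{equation}\label{repeq}
\frac{Z_n(0,\Phi)}{Z_n(0,0)}=\frac{Z^+(\T)+Z^-(\T)}2+\sum_{\cN}\rho(\cN)Z^+(D_+)Z^-(D_-)+O\big(e^{-L^{d+1}/2}\big),
\end{equation}
where $|\rho(\gamma)|\leq e^{-\tau|\Gamma|}$ and $|\rho(\cN)|\leq e^{-\tau|\cN|}$. Taking the adjoint of $\Phi$ conjugates $\rho(\gamma)$. Flipping the spins in $\Phi$ has the same effect on $\rho(\gamma)$ as reversing all signs of $\gamma$.
\end{proposition}

The estimate \eqref{F2} makes contours improbable, but does not make their weights factorize. We obtain factorization by generating $\omega$ from independent random variables. Two lemmas prepare the proof.

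\subsection*{Clusters near a defect}

Let $\cD\subset\T$ be such that every $x\notin\cD$ is regular. A \textit{core} of $\cD$ is either a short component of $\cD$, or the union of all its long components, if there are any. For a core $K$, let $B_K=\bigcup_{x\in K}B_x$. Let $\cG_K$ be the graph formed by the vertices and open edges inside $B_K$ or inside some $B^1_y$, $y\in\partial K$, with one modification: for each component $H$ of $\T\setminus K$, the big clusters of the sites of $\partial K\cap H$ are joined together. A vertex is \textit{attached} to $K$ if it lies in $B_K$, or lies both in $B_y$ and in the big cluster of $y$ for some $y\in\partial K$.

A function $s:\T\setminus\cD\to\{\pm1\}$ is \textit{admissible} if it takes equal values at adjacent sites. Given such an $s$ and a function $w_K$ of the spins in $B_K$, let $F_K(s)$ be the average of
\begin{equation*}
w_K(\sigma)\,\mathbf{1}\{\text{the big cluster of $y$ has spin $s(y)$ for all $y\in\partial K$}\}
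\end{equation*}
over independent uniform spins on the components of $\cG_K$. If $K$ is short, we make one exception: the component containing the exterior big clusters is given the spin prescribed by $s$.

\begin{lemma}\label{cores}
(a) Two vertices attached to $K$ are connected in $\omega$ if and only if they are connected in $\cG_K$.

(b) With $\theta=1$ if $\cD$ has a long component, and $\theta=1/2$ otherwise,
\begin{equation}\label{spins}
\E\Big[\prod_Kw_K(\sigma)\,\Big|\,\omega\Big]=\theta\sum_{s\text{ admissible}}\ \prod_KF_K(s).
\end{equation}
\end{lemma}

\begin{proof}
We make three observations. First, the big clusters of adjacent regular sites $x,y$ intersect, because both contain a path crossing $B_y$. Second, if $y$ is regular, a vertex of $B_y$ whose cluster in $\omega$ has diameter at least $N-1$ lies in the big cluster of $y$. Third, consider a path in $\T$ that meets only short components of $\cD$, and whose endpoints lie in the exterior of each component it meets. Then
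\begin{equation}\label{detour}
\text{its endpoints are joined by a path in $\T\setminus\cD$.}
\end{equation}
Indeed, by \eqref{timar}, the stretch from the first to the last visit of a component can be replaced by a path along its exterior boundary.

(a) Any two sites of $\partial K\cap H$ are joined in $\T\setminus\cD$. This follows from \eqref{timar} if $K$ is short, and from \eqref{detour} otherwise. So the connections added in $\cG_K$ are present in $\omega$. Conversely, consider an open path between attached vertices, and a maximal stretch of it outside $B_K$. This stretch begins in some $B_y$ and ends in some $B_{y'}$, with $y,y'\in\partial K\cap H$ for one and the same $H$. If it stays in $B^1_y$ or in $B^1_{y'}$, it belongs to $\cG_K$. Otherwise its ends lie in the big clusters of $y$ and $y'$, which are joined in $\cG_K$.

(b) Order the cores, the long one first and the short ones by decreasing size of their fills. Each core then lies in the exterior of all later ones. The spins of the big clusters form an admissible function. We decompose the expectation according to its value $s$, by inserting for each core the indicator appearing in $F_K(s)$, and integrate out the cores from last to first.

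Let $K$ be short, and suppose that a cluster of $\omega$ contains vertices attached to $K$ and to an earlier core. This cluster has diameter at least $N-1$, and it meets $B_y$ for some exterior $y\in\partial K$. So it is the cluster containing the exterior big clusters of $K$. The other clusters attached to $K$ are therefore not attached to earlier cores. By (a), averaging over their spins gives $F_K(s)$, times the indicator that the exterior big clusters of $K$ have the prescribed spin.

If there is an earlier core, this last indicator is implied by those of the earlier cores. To see this, take a shortest path from $K$ to the union of the earlier cores, delete its endpoints and apply \eqref{detour}. If there is no earlier core, the indicator has mean $1/2$. This proves \eqref{spins}, the case $\cD=\emptyset$ being trivial.
\end{proof}

\subsection*{Dynamics}

Each edge carries a Poisson clock of rate one, and each ring comes with a uniform variable in $[0,1]$. We refer to these data together as the \textit{clocks}. At a ring, the edge is set open if the variable is below a threshold, and closed otherwise. The threshold is $\mathsf{p}$ if the endpoints are connected without the edge, and $\mathsf{p}/(2-\mathsf{p})$ if not. This heat-bath dynamics is monotone and preserves the FK measure \cite{Gr}. We realize $\omega$ as the state at time 0 of the stationary process on the torus.

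The \textit{upper} and \textit{lower} dynamics in a cube start with all edges open, respectively closed, and update only the edges of the cube. They sandwich the stationary process. For $t=0,1,\dots$, let $J_t=[-(t+1)N,-tN]$. We call $(x,t)$ \textit{good} if the upper and lower dynamics in $B^2_x$, started at time $-(t+2)N$, agree in $B^1_x$ and make $x$ regular at all times in $J_t$. Otherwise $(x,t)$ is \textit{bad}. If $(x,t)$ is good, the stationary process in $B^1_x$ during $J_t$ is a function of the clocks in $B^2_x$.

\begin{lemma}\label{good}
For every $\varepsilon>0$ there is $N$ such that, for all finite sets $W$ of space-time sites, the probability that all sites of $W$ are bad is at most $\varepsilon^{|W|}$.
\end{lemma}

\begin{proof}
We use an argument of Martinelli and Olivieri \cite{MO}, which was adapted to FK measures in \cite{HS}. Let $q(r)$ be the probability that the upper and lower dynamics in $\Lambda_r$ differ at the central edge $e$ after time $r$. Enlarging the cube or the time can only decrease this probability, so $q(r)\to0$ by \eqref{F1}. We claim that
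\begin{equation}\label{MO}
q(2r)\leq C\ell^dq(r)^2+Ce^{-c\ell},\qquad1\leq\ell\leq r.
\end{equation}
Run the two dynamics in $\Lambda_{2r}$. The probability that they differ somewhere in $\Lambda_\ell$ at time $r$ is at most $C\ell^dq(r)$. Given the past, they differ at $e$ at time $2r$ with probability at most $q(r)$. This accounts for the first term.

For the second, let $\omega'$ be the state at time $r$ of a stationary process in $\Lambda_{2r}$ lying between the two. Start two dynamics in $\Lambda_\ell$ from $\omega'$, one with all other edges open and one with all other edges closed. They remain ordered. The law of $\omega'$ in $\Lambda_\ell$ lies between $\phi^0_{\Lambda_\ell}$ and $\phi^1_{\Lambda_\ell}$. So the first process stays stochastically below $\phi^1_{\Lambda_\ell}$, and the second above $\phi^0_{\Lambda_\ell}$. By \eqref{F1}, they differ at $e$ at time $2r$ with probability at most $Ce^{-c\ell}$. If the original dynamics agree in $\Lambda_\ell$ at time $r$, they are sandwiched between these two from then on. This proves \eqref{MO}.

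Put $\tilde q(r)=q(r)+e^{-\sqrt r}$ and $\ell=\lceil C'\log(1/\tilde q(r))\rceil$, with $C'$ large. Then \eqref{MO} gives $\tilde q(2r)\leq\tilde q(r)^{4/3}$ for large $r$. Hence $q$ decays faster than any power.

At any fixed time after $-(t+1)N$, the requirements for $(x,t)$ to be good fail with probability at most $CN^dq(N)+Ce^{-cN}$. Here we have applied \eqref{F2} to the stationary wired process in $B^2_x$. Let $R$ be the number of edges in $B^2_x$. After the first failure, no clock in $B^2_x$ rings for a time $1/R$ with probability $1/e$. So $(x,t)$ is bad with probability at most $eR(N+1)$ times the fixed-time bound, which tends to 0 as $N\to\infty$. Finally, sites that are congruent modulo 5 depend on disjoint sets of clocks, and some congruence class contains at least $|W|/5^{d+1}$ sites of $W$.
\end{proof}

\subsection*{The expansion}

\begin{proof}[Proof of Proposition \ref{rep}]
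Let $\varepsilon>0$ be small, depending on $d$ and $\tau$, and fix $N$ by Lemma \ref{good}. Apply Lemma \ref{dyson} with $(1+\epsilon)^{N^d}-1\leq\varepsilon$, which fixes $\kappa_0$. Group the sets $Y$ according to the set $A\subset\T$ of blocks they meet. This gives
\begin{equation}\label{start}
\frac{Z_n(0,\Phi)}{Z_n(0,0)}=\sum_{A\subset\T}\E\big[w_A(\sigma)\big],\qquad|w_A|\leq\varepsilon^{|A|},
\end{equation}
where $w_A$ depends on the spins in the blocks of $A$ and factorizes over the components of $A$.

\medskip
\noindent\textit{Step 1: bubbles.} Let $T=L^{d+1}$. Given $A$, a \textit{bubble} is a component of the subset of $\T\times\{0,\dots,T\}$ formed by $A\times\{0\}$ and the bad sites. Let $\cD_t\subset\T$ be layer $t$ of this subset. All sites outside $\cD_t$ are regular throughout $J_t$. A connected set $W\subset\T\times\{0,\dots,T\}$ is \textit{heavy} if $|W|\geq L/10$, and \textit{light} otherwise. It is \textit{relevant} if it is heavy or meets layer 0. At most $C_d^k$ connected sets of size $k$ contain a given site. Since $T$ is polynomial in $L$, we have, for small $\varepsilon$ and large $L$,
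\begin{equation}\label{entropy}
\sum_{W\text{ heavy}}(3\sqrt\varepsilon)^{|W|}\leq\frac12,\qquad\sum_{W\ni(x,0)}(3\sqrt\varepsilon)^{|W|}\leq\frac12 .
\end{equation}

We discard from \eqref{start} the event that the heavy bubbles have total size greater than $T$. Summing first over $A$ and then over the family of heavy bubbles, we bound its contribution by
\begin{equation*}
(1+\varepsilon)^{L^d}e^{-T}\prod_{W\text{ heavy}}\big(1+(2e\varepsilon)^{|W|}\big)\leq e^{-T/2}.
\end{equation*}
This is the error term in \eqref{repeq}.

\medskip
\noindent\textit{Step 2: local reconstruction.} Assign each edge $\{u,u+e_i\}$ to the block containing $u$. Let $W$ be a light bubble meeting layer 0; it does not reach layer $T$. For $(x,t)\in W$, we compute the evolution of the edges of block $x$ during $J_t$, using only the clocks in blocks within distance 3 of the projection of $W$ to $\T$.

The sites adjacent to $W$ are good. So for each such site $(y,t)$, the process in $B^1_y$ during $J_t$ is known. We proceed forward in time. If $(x,t)\in W$, the edges of block $x$ are known at the start of $J_t$, because $(x,t+1)$ is in $W$ or adjacent to it. Suppose that one of them, $e$, rings during $J_t$. Let $K$ be the component of $\cD_t$ containing $x$. It is short, and $K\times\{t\}\subset W$. If $e$ lies in some $B^1_y$, $y\in\partial K$, its new value is known. If not, both its endpoints lie in $B_K$, and closing $e$ leaves all sites outside $\cD_t$ regular. By Lemma \ref{cores}(a), the threshold for the update can then be read off from $\cG_K$, which involves only known edges.

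The heavy bubbles are treated together. Since their total size is at most $T$, there is a first layer $t_*\leq T$ that none of them meets. We apply the same procedure to the union of those lying in the layers $t<t_*$. Now $K$ may also be the long core of $\cD_t$. It is contained in that union, and Lemma \ref{cores}(a) applies to it as well. Only clocks within distance 3 of the projections of the heavy bubbles are used.

In particular, we have computed $\cG_K$ at time 0 for every core $K$ of $\cD_0$, and hence the factors $F_K(s)$ in \eqref{spins}, with $w_K=w_{A\cap K}$. From now on, $F_K$ denotes the output of this procedure. It is defined for any prescribed family of bubbles, provided the sites adjacent to them are good, and $|F_K|\leq\varepsilon^{|A\cap K|}$.

\medskip
\noindent\textit{Step 3: inclusion-exclusion.} Let $\cW$ be a pairwise compatible family of relevant sets covering $A\times\{0\}$. Let $\chi_W$ be the indicator that all sites of $W\setminus(A\times\{0\})$ are bad and all sites adjacent to $W$ are good. The indicator that $\cW$ is the family of \textit{all} relevant bubbles equals
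\begin{equation*}
\sum_{\cW'}(-1)^{|\cW'|}\prod_{W\in\cW\cup\cW'}\chi_W,
\end{equation*}
where $\cW'$ runs over families of further relevant sets, compatible with each other and with those of $\cW$. Up to the discarded term, \eqref{start} thus equals
\begin{equation}\label{full}
\sum_{A,\cW,\cW'}\theta\,(-1)^{|\cW'|}\sum_{s}\E\Big[\prod_{W\in\cW\cup\cW'}\chi_W\prod_KF_K(s)\Big].
\end{equation}
Here the heavy members of $\cW$ have total size at most $T$. The set $\cD_0$, its cores, the admissible $s$, the factors $F_K$ and $\theta$ are all defined from $A$ and $\cW$, without reference to $\cW'$.

\medskip
\noindent\textit{Step 4: factorization.} The \textit{shadow} of $W$ is the set of sites within distance 3 of its projection, together with a segment of $|W|$ steps in the first coordinate direction, starting from a site of the projection. For light $W$, we choose this site by a translation-covariant rule. The shadow is connected and has at most $8^d|W|$ sites. Because of the segment, it is long whenever $W$ is heavy.

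Let $S$ be the union of the shadows of the members of $\cW\cup\cW'$. We divide $S$ into \textit{parts}: its short components, and the union $\cN$ of its long ones. Each $\chi_W$ and each $F_K$ depends only on the clocks in one part, so the expectation in \eqref{full} factorizes over the parts. Sets $W$ belonging to different parts are automatically compatible. The size restriction and the value of $\theta$ concern only $\cN$, and $\theta=1/2$ if $\cN$ is empty. Moreover, $\cD_0\cup\partial\cD_0\subset S$. Therefore, once $S$ and the values of $s$ off $S$ are fixed, all remaining sums factorize too. The factor belonging to a part depends only on that part and on the values of $s$ on its boundary.

By \eqref{timar} and \eqref{detour}, applied to $S$, the admissible functions on $\T\setminus S$ correspond bijectively to the following data: a sign on each component of $\T\setminus\cN$, and matching signs for the short components of $S$. Calling the factors $\rho(\gamma)$ and $\rho(\cN)$, we obtain \eqref{repeq}. A short component $\Gamma$ involves only light sets that meet layer 0 and satisfy $|W|\leq\diam\Gamma$. So $\rho(\gamma)$ is translation-invariant and independent of $L$. It inherits holomorphy and the two symmetries from $w_A$.

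It remains to bound the factor belonging to a part $\Gamma$. For each $W$ there are at most $3^{|W|}$ ways to choose its intersection with $A\times\{0\}$ and to decide whether it belongs to $\cW$ or $\cW'$. There are at most $2^{|\Gamma|}$ choices of $s$. By Lemma \ref{good}, each term is bounded by $\prod_W\varepsilon^{|W|}$. Since $\sum_W|W|\geq8^{-d}|\Gamma|$, \eqref{entropy} bounds the factor by
\begin{equation*}
2^{|\Gamma|}\,\varepsilon^{8^{-d}|\Gamma|/2}\prod_{W}\big(1+(3\sqrt\varepsilon)^{|W|}\big)\leq\big(2e\,\varepsilon^{8^{-d}/2}\big)^{|\Gamma|},
\end{equation*}
where the product is over the relevant sets projecting into $\Gamma$. For small $\varepsilon$, this is at most $e^{-\tau|\Gamma|}$.
\end{proof}

\section{The two phases and the zeroes}\label{phases}

We now fix $\tau=\tau_0+7b$ and analyze \eqref{repeq}. The method is that of Zahradn\'ik \cite{Za}, as developed for complex weights and for the torus in \cite{BI,BK,BBCK}. We include the arguments, in a form suited to our weights.

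\subsection*{Truncated pressures}

For an $s$-contour $\gamma$, let $I_\gamma$ be the union of its holes of sign $-s$, with the sites of $\partial\Gamma$ removed. Thus $|\partial I_\gamma|\leq b|\Gamma|$ and $|I_\gamma|\leq|\Gamma|\diam\Gamma\leq|\Gamma|^2$. Summing over the outermost contours and iterating, one finds that $Z^s(D)$ is the partition function $\Xi(D)$ of the $s$-contours with activities
\begin{equation}\label{zeta}
\zeta(\gamma)=\rho(\gamma)\,Z^{-s}(I_\gamma)/Z^s(I_\gamma),
\end{equation}
provided these denominators do not vanish.

Fix a smooth $\chi:\mathbb{R}\to[0,1]$, equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$, with $|\chi'|\leq2$. By induction on the diameter, define
\begin{equation*}
\hat\zeta(\gamma)=\rho(\gamma)\,e^{\Delta_\gamma}\,\chi\big(\re\Delta_\gamma-3b|\Gamma|\big),\qquad\Delta_\gamma=\log\hat Z^{-s}(I_\gamma)-\log\hat Z^s(I_\gamma),
\end{equation*}
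where $\hat Z^s(D)$ is the polymer partition function of the $s$-contours with activities $\hat\zeta$. Since $|\hat\zeta(\gamma)|\leq e^{-(\tau-4b)|\Gamma|}$, the expansion \eqref{KP} always applies. Let $\hat\psi_\pm$ be the corresponding pressures, and put
\begin{equation*}
a=\re(\hat\psi_+-\hat\psi_-).
\end{equation*}
Call $\gamma$ \textit{small} if $|a|\diam\Gamma\leq1$, and \textit{large} otherwise. For small $\gamma$, \eqref{bulk} gives $|\re\Delta_\gamma|\leq3b|\Gamma|$, so the cutoff is inactive. By induction on the diameter,
\begin{equation}\label{small}
Z^\pm(I_\gamma)=\hat Z^\pm(I_\gamma)\quad\text{and}\quad\zeta(\gamma)=\hat\zeta(\gamma)\quad\text{for all small }\gamma.
\end{equation}

\begin{lemma}\label{smooth}
On the ball $\norm{\Phi}_{\kappa_0}<1$, the functions $\hat\psi_\pm$ and $|D|^{-1}\log\hat Z^\pm(D)$ are smooth. Their real directional derivatives of order $j$, in directions of norm one, are bounded by constants $M_j$ independent of $D$.
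\end{lemma}

\begin{proof}
We use induction on $j$ and, for fixed $j$, on $|D|$. Cauchy's estimate gives $|\partial^i\rho(\gamma)|\leq i^ie^{-\tau|\Gamma|}$. If the fill of $\Gamma$ lies in $D$, then $|I_\gamma|<|D|$, so that $|\partial^i\Delta_\gamma|\leq2M_i|\Gamma|^2$ for $1\leq i\leq j$. Hence
\begin{equation*}
|\partial^i\hat\zeta(\gamma)|\leq\big(C_j|\Gamma|^{2i}+6M_j|\Gamma|^2\,\mathbf{1}_{i=j}\big)e^{-\tau_0|\Gamma|},\qquad1\leq i\leq j,
\end{equation*}
where $C_j$ depends on $M_1,\dots,M_{j-1}$ but not on $M_j$. Differentiating \eqref{KP} term by term, we obtain $|\partial^j\log\hat Z^\pm(D)|\leq(C_j'+6\varepsilon_dM_j)|D|$, with $C_j'$ independent of $M_j$. The choice $M_j=2C_j'$ closes the induction. The same bounds apply to the series for $\hat\psi_\pm$.
\end{proof}

Set $f_\pm=p(0,0)+N^{-d}\hat\psi_\pm$.

\begin{proposition}\label{two}
Let $\norm{\Phi}_{\kappa_0}<1$ and let $L$ be large. If $|a|\geq1/L$, then $Z_n(0,\Phi)\neq0$. If $|a|\leq1/L$, then $Z^\pm(\T)=\hat Z^\pm(\T)=\exp[L^d\hat\psi_\pm+O(e^{-cL})]$, and
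\begin{equation}\label{twoterms}
\frac{2Z_n(0,\Phi)}{Z_n(0,0)}=Z^+(\T)+Z^-(\T)+O(e^{-cL})\max_\pm|Z^\pm(\T)|.
\end{equation}
These statements are uniform in $\Phi$ of given range. For self-adjoint $\Phi$, the $f_\pm$ are real, and
\begin{equation}\label{max}
|p(0,\Phi)-\max(f_+,f_-)|\leq e^{-1/|a|},
\end{equation}
where the right side is read as 0 if $a=0$.
\end{proposition}

\begin{proof}
By symmetry we may assume $a\geq0$. Suppose first that $a>0$. Call a $+$-contour \textit{stable} if $Z^+(I_\gamma)\neq0$ and $|Z^-(I_\gamma)|\leq e^{3b|\Gamma|}|Z^+(I_\gamma)|$. Small $+$-contours are stable. Let $\psi$ be the pressure of the stable $+$-contours and $\psi'$ that of the small $-$-contours, both with activities \eqref{zeta}. By \eqref{tail} and \eqref{small},
\begin{equation}\label{close}
|\psi-\hat\psi_+|,\ |\psi'-\hat\psi_-|\leq e^{-1/a}/4\leq a/4,
\end{equation}
so that $\re(\psi-\psi')\geq a/2$. We prove, by induction on $|D|$, that all $+$-contours with fill in $D\subset\Z^d$ are stable and that
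\begin{equation}\label{upper}
|Z^\pm(D)|\leq e^{\re\psi|D|+2|\partial D|}.
\end{equation}

Stability follows from the induction hypothesis for $I_\gamma$ and from \eqref{bulk}. The bound for $Z^+(D)$ is then \eqref{bulk}. In $Z^-(D)$, fix the outermost large contours $\gamma_1,\gamma_2,\dots$, and let $E$ be what remains of $D$ after their fills and the sets $\partial\Gamma_i$ are removed. No contour surrounds any $\gamma_i$, and $E$ contains only small contours. We use \eqref{bulk} in $E$, and the induction hypothesis in the holes of the $\gamma_i$. Since $|\partial E|\leq|\partial D|+b\sum|\Gamma_i|$ and $|\psi|\leq1$, this gives
\begin{equation}\label{step}
|Z^-(D)|\leq e^{\re\psi|D|+|\partial D|}\sum_{\{\gamma_i\}}e^{-a|E|/2}\prod_ie^{-(\tau-4b)|\Gamma_i|}.
\end{equation}
To bound the sum, consider the polymer gas of large $-$-contours with activities $e^{-(\tau-6b-1)|\Gamma|}$. By \eqref{tail}, its pressure satisfies $0\leq\tilde\psi\leq a/4$. We sum its partition function over the outermost contours, and apply \eqref{bulk} both in their holes and in $D$:
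\begin{equation*}
\sum_{\{\gamma_i\}}e^{\tilde\psi(|D|-|E|)}\prod_ie^{-(\tau-4b-1)|\Gamma_i|}\leq\tilde\Xi(D)\leq e^{\tilde\psi|D|+|\partial D|}.
\end{equation*}
Inserting this into \eqref{step}, we obtain
\begin{equation}\label{gain}
|Z^-(D)|\leq e^{\re\psi|D|+2|\partial D|}\max_{\{\gamma_i\}}\exp\Big[-\frac a4|E|-\sum_i|\Gamma_i|\Big],
\end{equation}
which completes the induction. If $a=0$, all contours are small, and \eqref{upper} holds with $\psi=\hat\psi_+$.

For $D\subset\T$ and large $L$, the same computation gives \eqref{upper} and \eqref{gain} with an extra factor 2. A network thus contributes at most $4e^{\re\psi L^d-(\tau-3b)|\cN|}$ to \eqref{repeq}. Each of its components has at least $L/10$ sites. So the sum over networks and the error term in \eqref{repeq} are together $O(e^{-cL})e^{\re\psi L^d}$. Also $Z^+(\T)=\exp[\psi L^d+O(e^{-cL})]$.

If $a\leq1/L$, all short contours are small, and \eqref{twoterms} follows from \eqref{small}. If $a\geq1/L$, we use \eqref{gain} with $D=\T$. There $|E|+L\sum_i|\Gamma_i|\geq L^d$, so the maximum is at most $e^{-L^{d-1}/4}$. Hence $Z^+(\T)$ dominates all other terms in \eqref{repeq}, and $Z_n\neq0$.

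For self-adjoint $\Phi$, all activities are real and $\hat Z^\pm>0$. Letting $L\to\infty$, we get $p(0,\Phi)=p(0,0)+N^{-d}\psi$, both for $a>0$ and for $a=0$. Now \eqref{max} follows from \eqref{close}.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}

Let $\beta>\beta_c$. We include the field in the interaction by adding $-h\sigma_u$ to $\Phi(\{u\})$. We write $f_\pm(h,\Phi)$ for the resulting functions, and put $g=f_+-f_-$. If $\Phi$ is even and self-adjoint, the symmetries in Proposition \ref{rep} give
\begin{equation}\label{sym}
f_-(h,\Phi)=f_+(-h,\Phi),\qquad f_+(\bar h,\Phi)=\overline{f_+(h,\Phi)}.
\end{equation}
In particular $\re g(it,\Phi)=0$ for real $t$.

We first check that the field distinguishes the two phases. Let $\partial$ denote the derivative in $\re h$. For $\Phi=0$ and real $h$, \eqref{max} and \eqref{sym} give $p(h,0)=p(0,0)+|\partial f_+(0,0)|\,|h|+O(h^2)$. Hence $|\partial g(0,0)|=2m^*>0$. The two signs enter the argument symmetrically, so we may take $\partial g(0,0)=2m^*$.

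Note that $\norm{\Phi}_{\kappa_0}\leq e^{\kappa_0-\kappa}\norm{\Phi}_\kappa$ for $\kappa\geq\kappa_0$. By Lemma \ref{smooth}, we can choose $t_0$ small and then $\kappa$ large, so that Proposition \ref{two} applies and
\begin{equation}\label{nondeg}
|\partial g(h,\Phi)-2m^*|\leq m^*/4,\qquad|\re g(it,\Phi)|\leq C\norm{\Phi}_{\kappa_0}<m^*t_0,
\end{equation}
whenever $|\re h|,|\im h|,|t|\leq2t_0$ and $\norm{\Phi}_\kappa\leq2$. We also take $\kappa$ large enough for Proposition \ref{outer} with $\eta=t_0$.

\medskip
\noindent\textit{Part (ii).} By \eqref{nondeg}, the equation $\re g(x+it,\Phi)=0$ has a unique solution $x=h_c(t)$ in $(-t_0,t_0)$. It is $O(\norm{\Phi}_\kappa)$ and smooth in $(t,\Phi)$. A zero $h$ in the strip has $|\re h|<t_0$, by Proposition \ref{outer}. By Proposition \ref{two}, it satisfies
\begin{equation}\label{zeroeq}
n^dg(h,\Phi)\in i\pi(2\Z+1)+O(e^{-cn}).
\end{equation}
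Taking real parts and using \eqref{nondeg} proves (ii). The argument covers all $\Phi$ with $\norm{\Phi}_\kappa\leq2$, self-adjoint or not.

\medskip
\noindent\textit{Part (i).} Let $\Psi$ be any self-adjoint interaction, and let $h_1\neq h_c$ be real. By what was just proved, $Z_n(h,\Phi+u\Psi)\neq0$ in a fixed complex neighborhood of $(h,u)=(h_1,0)$, for all large $n\in N\mathbb{N}$. Since $|Z_n|\leq e^{Cn^d}$, the theorems of Vitali and Hurwitz, applied to $Z_n^{1/n^d}$ as in \cite{FR}, show that $p(h,\Phi+u\Psi)$ is analytic there.

At $(h_c,\Phi)$ we have $a=0$, and $a$ is Lipschitz. So \eqref{max} gives
\begin{equation}\label{tangent}
\frac{d}{du}\,p(h_c,\Phi+u\Psi)\Big|_{u=0+}=\max\{\ell_+(\Psi),\ell_-(\Psi)\},
\end{equation}
where the linear functionals $\ell_\pm$ are the differentials of $f_\pm$. In particular, $\partial_hp$ jumps by $\partial g(h_c,\Phi)=2m^*+O(\norm{\Phi}_\kappa)$. This is positive by \eqref{nondeg}, so $\ell_+\neq\ell_-$.

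Equilibrium states $\nu$ are in affine one-to-one correspondence with the tangent functionals of the convex function $p$, through $\Psi\mapsto-\nu(A_\Psi)$, where $A_\Psi=\sum_{X\ni0}\Psi(X)/|X|$; see \cite{Is}. For $h\neq h_c$ there is only one tangent functional. At $h_c$, the tangent functionals are the linear functionals bounded above by \eqref{tangent}, that is, the convex combinations of $\ell_+$ and $\ell_-$. This proves (i).

\medskip
\noindent\textit{Part (iii).} We use the symmetry argument of \cite{BBCKK}. For even $\Phi$, \eqref{sym} gives $h_c(t)=0$ and $g(it,\Phi)=2i\vartheta(t)$, where $\vartheta(t)=\im f_+(it,\Phi)$ is smooth and odd. In a rectangle $|\re h|<c'/n$, $|\im h|<3t_0/2$, we have $|a|\leq1/L$. There
\begin{equation*}
G(h)=\log Z^+(\T)-\log Z^-(\T)
\end{equation*}
is holomorphic, is purely imaginary on the imaginary axis, and equals $n^dg+O(e^{-cn})$. By Lemma \ref{smooth}, the function $n^{-d}\log(\hat Z^+(\T)/\hat Z^-(\T))$, which converges uniformly to $g$, has bounded second derivatives. So its first derivatives converge as well. Hence $|n^{-d}G'-2m^*|\leq m^*/2$ in the rectangle, and the Cauchy-Riemann equations give $2\vartheta'(t)=\partial g(it,\Phi)$. Thus $\vartheta'>0$, and $\vartheta'(0)$ is half the jump of $\partial_hp$, which is $\partial_hp(0+,\Phi)$.

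Let $h_k$ be the points of the imaginary axis at which $G(h_k)=i\pi(2k-1)$. By \eqref{zeroeq} and the bound on $G'$, each zero in the strip lies within $O(e^{-cn})$ of some $h_k$. On the disc $|h-h_k|\leq n^{-d}/10$, \eqref{twoterms} shows that $Z_n$ equals $1+e^G+O(e^{-cn})$, up to a non-vanishing holomorphic factor. Comparing this with $-2m^*n^d(h-h_k)$, we see from Rouch\'e's theorem that the disc contains exactly one zero, counted with multiplicity. Both the disc and the zero set of $Z_n$ are invariant under $h\mapsto-\bar h$. So this zero is purely imaginary. Formula \eqref{quant} and the count of the zeroes now follow from \eqref{zeroeq}.

\medskip
\noindent\textit{The case $\beta<\beta_c$.} We repeat Section \ref{contours}, now calling $x$ regular if $B^1_x$ contains \textit{no} cluster of diameter at least $N-1$. The bound $\phi^1_{\Lambda_r}(0\leftrightarrow\text{distance }r)\leq e^{-cr}$ of \cite{DRT} implies \eqref{F1} and \eqref{F2}, so Lemma \ref{good} holds.

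We take every component $K$ of $\cD$, short or long, as a core. A cluster meeting $B_K$ cannot pass through the regular blocks around it. It is therefore contained in $\cG_K$, now defined without added connections, and meets no other core. So \eqref{spins} is replaced by a plain product of averages over the cores, and each bubble of size at most $T$ that meets layer 0 is reconstructed on its own. We declare only the sets meeting layer 0 to be relevant, and discard the event that a relevant bubble has size greater than $T$. Steps 3 and 4 then give
\begin{equation*}
Z_n(0,\Phi)/Z_n(0,0)=\Xi+O\big(e^{-L^{d+1}/2}\big),
\end{equation*}
where $\Xi$ is a partition function of connected subsets of $\T$, without signs, with activities bounded by $e^{-\tau|\Gamma|}$. By \eqref{KP}, $|\Xi|\geq e^{-L^d}$. So $Z_n(h,\Phi)\neq0$ for small complex $h$ and $\Phi$. Proposition \ref{outer} covers the rest of a strip. Analyticity and uniqueness follow as in part (i). \qed

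\section{Applications}\label{apps}

We begin with the Curie temperature, which turns out to be continuous under perturbations of any kind, in the following sense.

\begin{proposition}
Let $\Psi$ be a self-adjoint interaction, and let $\mathcal{B}$ be a compact subset of $(0,\infty)\setminus\{\beta_c\}$. There is $\lambda_0>0$ such that the Hamiltonian
\begin{equation*}
-\sum_{\langle u,v\rangle}\sigma_u\sigma_v+\lambda\sum_X\Psi(X),\qquad|\lambda|\leq\lambda_0,
\end{equation*}
has the following properties at every inverse temperature $\beta\in\mathcal{B}$. If $\beta<\beta_c$, its equilibrium state is unique in every magnetic field. If $\beta>\beta_c$, it is unique except at one value of the field, where exactly two extremal equilibrium states coexist.
\end{proposition}

\begin{proof}
Apply Theorem \ref{main} at $\beta_0\in\mathcal{B}$, and include both $\beta\lambda\Psi$ and the change from $\beta_0$ to $\beta$ in $\Phi$. This covers a neighborhood of $(\beta_0,0)$ in the $(\beta,\lambda)$-plane. The claim follows by compactness.
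\end{proof}

Examples are antiferromagnetic next-nearest-neighbor couplings, four-spin couplings of either sign, transverse fields and quantum exchange terms. These are even, so the transition stays at $h=0$ and there is spontaneous magnetization. Three-spin couplings are covered too. They describe a lattice gas without particle-hole symmetry.

\bigskip

\noindent Next, we extend the analyticity of correlations proved in \cite{FR} to these systems. Let $\beta>\beta_c$, and let $\nu_h$ be the equilibrium state at $h\neq h_c$. Every self-adjoint local observable has the same expectation as some $A_\Psi$, and $\nu_h(A_\Psi)=-\partial_up(h,\Phi+u\Psi)|_{u=0}$. The argument for part (i) applies along each of the two simply connected regions
\begin{equation*}
\big\{h:\ |\im h|<t_0,\ \pm(\re h-h_c(\im h))>0\big\}.
\end{equation*}
So all local expectations continue holomorphically to these regions.

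At $h_c$, let $\nu_\pm$ be the two extremal states. For real $u$, \eqref{twoterms} gives
\begin{equation*}
\frac{Z_n(h_c,\Phi+un^{-d}\Psi)}{Z_n(h_c,\Phi)}\longrightarrow\frac12\Big(e^{-u\nu_+(A_\Psi)}+e^{-u\nu_-(A_\Psi)}\Big).
\end{equation*}
The logarithms are convex in $u$, so their derivatives at $u=0$ converge. The periodic states, with $n\in N\mathbb{N}$, therefore converge to $(\nu_++\nu_-)/2$, even when no symmetry relates the two phases. This is the equal-weight rule of \cite{BI,BK}, now at every $\beta>\beta_c$.

\bigskip

\noindent Finally, take $\Phi=0$ and write $e^{-2h}=e^{i\alpha}$. For every $\beta>\beta_c$, \eqref{quant} shows that, on the arc $|\alpha|<2t_0$, the limiting distribution of Lee-Yang zeroes of the Ising model is absolutely continuous, with the smooth and strictly positive density $\vartheta'(\alpha/2)/2\pi$. Its value at $\alpha=0$ is $m^*/2\pi$. This is the relation that Lee and Yang \cite{LY} obtained on the assumption that such a density exists.

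\end{document}
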